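# Tight Bounds for Scheduling with Resource and Precedence Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the approximability of scheduling unit-time tasks under precedence constraints and a fixed number $s$ of renewable resources. Garey, Graham, Johnson and Yao obtained the ratio $17s/10+1$ for this problem in 1976. We show that, unless P = NP, the best ratio attainable in polynomial time is exactly $1+hs$, where $h=1+\frac12+\frac16+\frac1{42}+\dots\approx1.69103$. The previous lower bounds were $2$ for one resource and $\Omega(\log s)$ for large $s$. In particular, bin packing with precedence constraints has approximation threshold $2.69103\ldots$

The same threshold holds for preemptive tasks of arbitrary length. It becomes $2+hs$ when the input also limits the number of processors. For assembly line balancing, where a task may share a bin with its predecessors, we raise Queyranne's 1985 lower bound from $3/2$ to $h$, and we show that the threshold with $s$ resources is $hs+O(\sqrt s)$.

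## 1 Introduction

Tasks in a project or a parallel computation wait for two reasons: their predecessors are unfinished, or a shared resource is in use. Each kind of constraint is well understood when the tasks have unit length. With precedence constraints alone, it is optimal to start every task as early as possible. With $s$ resources alone, the problem is $s$-dimensional vector bin packing, which has an $O(1+\log s)$-approximation for fixed $s$ [6].

The two kinds of constraint together form the model of Garey and Graham [12]. Its unit-time case was studied by Garey, Graham, Johnson and Yao [13], who showed that list scheduling by levels has ratio $17s/10+1$. For list scheduling by decreasing demand, they placed the ratio between about $1.69s+1$ and $17s/10+1$. The case $s=1$ is known as *bin packing with precedence constraints* [9], and also as precedence-constrained strip packing with uniform heights [1]. To our knowledge, the bound of [13] has not been improved.

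The known lower bounds are much weaker, and come from special cases. Identical processors are a single resource with equal demands. For them, hardness of $2-\epsilon$ was proved by Svensson [20] under a variant of the Unique Games Conjecture, and recently by Jansen and Ohnesorge [15] under P ≠ NP. Vector bin packing contributes a lower bound of $\Omega(\log s)$ for large fixed $s$ [19]. The threshold was therefore undetermined for every $s$, and it was not known whether it grows logarithmically or linearly with $s$.

**Our results.** We determine the threshold for every $s$. Define
$$a_1=1,\qquad a_{i+1}=a_i(a_i+1),\qquad h=\sum_{i\ge1}\frac1{a_i}=1.69103\ldots$$

**Theorem 1.** *Fix $s\ge1$. Minimising the makespan of unit-time tasks with $s$ resources and precedence constraints admits a polynomial-time $(1+hs)$-approximation. For every $\epsilon>0$, it is NP-hard to approximate within $1+hs-\epsilon$.*

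The main contribution is the lower bound. It uses tasks with demands just above $1/2,1/3,1/7,1/43,\dots$ on each resource. One task of every kind fits in a single time step, so $n$ tasks of each kind need only $n$ steps if they can be mixed. If the kinds must be processed one after another, they need about $hsn$ steps. We put the kinds on successive layers of a graph for which it is NP-hard to tell whether the layers can overlap in time. Layers of long chains of tasks with no demand supply the additive $1$.

The threshold extends to two other standard models.

**Theorem 2.** *Both parts of Theorem 1 hold for preemptive tasks of arbitrary length. If the input also specifies a number $m$ of identical processors, then both parts hold with $2+hs$ in place of $1+hs$, for unit-time tasks and for preemptive tasks.*

In *assembly line balancing*, a task may be placed in the same bin as its predecessors. For one resource, a ratio of $2$ is easy to achieve, and Queyranne [18] proved an asymptotic lower bound of $3/2$.

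**Theorem 3.** *For every fixed $s\ge1$ and $\epsilon>0$, assembly line balancing with $s$ resources is NP-hard to approximate within $hs-\epsilon$. It admits a polynomial-time $(hs+8\sqrt s)$-approximation.*

All our lower bounds remain valid if the algorithm is allowed an additive constant. We also show that the decreasing-demand rule of [13] has ratio at least $17s/10+1$. This closes the gap left for that rule and shows that it does not attain the threshold.

**Further related work.** Bazzi and Norouzi-Fard [4] formulated the $k$-partite gap problem that we use, as a hypothesis extending a bipartite result of Bansal and Khot [3]. The staggered schedule and the chain layers in our reduction are also taken from [4]. Fagnon, Kacem, Lucarelli and Simon [11] applied that hypothesis to platforms with two machine types. Jansen and Ohnesorge [15] proved NP-hardness of such a layered problem from Bonnet's form [7] of the hardness of Uniform Sparsest Cut [17].

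The demands above are the classical bad example for harmonic packing [13, 2, 16]. Our upper bounds use a weight function introduced by Epstein and Levin [10] for bin packing with conflicts, together with their bound for First Fit Decreasing. We extend that bound to a limited number of processors.

Two neighbouring problems have no constant ratio unless P = NP. One is the non-preemptive problem with arbitrary lengths [8]. The other has unit tasks, each occupying one whole resource, and an unrestricted number of resources [14].

**Outline.** Section 2 defines the problems and states the hardness result that we take from the literature. Section 3 states the $k$-partite gap problem, whose hardness is derived in Appendix A. Sections 4 and 5 prove the lower and upper bounds. Appendix B treats the decreasing-demand rule.

## 2 Preliminaries

An instance consists of a partially ordered set of tasks. Task $j$ has a rational length $p_j>0$ and a rational demand $d_r(j)\in[0,1]$ for each resource $r\in\{1,\dots,s\}$. Its *size* is $x_j=\max_r d_r(j)$. A task of size zero is *null*. A set of tasks *fits* if its total demand for each resource is at most $1$.

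In a schedule, the tasks running at any moment must fit, and a task may start only after all its predecessors have finished. We minimise the makespan and denote the optimum by OPT. We consider the following settings.

- **Unit time.** Every $p_j$ equals $1$, and tasks run without interruption.
- **Preemptive.** Lengths are arbitrary. A task may be interrupted and resumed, and it holds resources only while running.
- **Limited processors.** In either setting above, at most $m$ tasks may run at once. When there is no such limit we write $m=\infty$ and $1/m=0$.

In assembly line balancing, tasks have no lengths and are assigned to a sequence of bins. Each bin must fit, and no task may be in an earlier bin than one of its predecessors. We minimise the number of bins.

For a graph with edge weights $w$, let $w(\partial S)$ be the total weight of the edges leaving $S$. The only hardness result we use is the following, which Bonnet extracts from the reduction in [17].

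**Theorem 4 ([7, Lemma 3]).** *Let $\eta=1/40000$. For every integer $H\ge1$ there are a constant $W$ and a polynomial-time reduction with the following properties. It maps a 3-CNF formula to a graph $J$ on $\nu\ge2$ vertices, with nonnegative rational edge weights of total at most $W$.*

- *If the formula is satisfiable, some vertex set $A$ satisfies $w(\partial A)\le1$ and $\eta\nu\le|A|\le(1-\eta)\nu$.*
- *Otherwise, every vertex set $S$ satisfies $w(\partial S)\ge H|S|(\nu-|S|)/\nu^2$.*

## 3 The Ordered $k$-partite Problem

Consider a directed graph with layers $V_1,\dots,V_k$, in which every arc goes from a layer to the next one.

**Theorem 5.** *Fix integers $k,Q\ge2$ and $n_0$, and fix $\delta\in(0,1)$. Given such a graph with $|V_1|=\dots=|V_k|=n\ge n_0$, it is NP-hard to distinguish between the following cases.*

- *YES Case: Each $V_\ell$ has a partition into parts $V_{\ell,0},\dots,V_{\ell,Q-1}$ of size at most $(1+\delta)n/Q$, such that every arc from $V_{\ell,b}$ ends in a part $V_{\ell+1,b'}$ with $b'\ge b$.*
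- *NO Case: For every $\ell<k$ and all $S\subseteq V_\ell$ and $T\subseteq V_{\ell+1}$ with $|S|,|T|\ge\delta n$, there is an arc from $S$ to $T$.*

This is the hypothesis of [4], with upper rather than lower bounds on the sizes of the parts. We do not claim it as new: Jansen and Ohnesorge [15, Lemma 15] derive a statement of this kind from Theorem 4. Appendix A gives a full proof of the form stated here.

## 4 Lower Bounds

### 4.1 Unit-time and preemptive tasks

Fix integers $I\ge2$ and $R\ge3$, and let $h_I=\sum_{i\le I}1/a_i$. We use $g=sI$ *types* of unit-length tasks. For $r\le s$ and $i\le I$, a task of type $(r,i)$ has demand
$$\frac1{a_i+1}+\frac1{I\,a_{I+1}}$$
for resource $r$, and no other demand.

**Observation 6.** *A set with at most one task of each type fits. At most $a_i$ tasks of type $(r,i)$ can run at once.*

*Proof.* Since $1/(a_i+1)=1/a_i-1/a_{i+1}$, the $I$ demands on one resource sum to exactly $1$. The second claim holds because the demand of type $(r,i)$ exceeds $1/(a_i+1)$. ∎

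#### Reduction

Apply Theorem 5 with
$$k=R(g+1),\qquad Q=gR,\qquad \delta=1/R,\qquad n_0\ge QR.$$
Divide the layers into $R$ consecutive *rounds*, numbered $\rho=0,\dots,R-1$. Each round consists of $g$ *work layers*, one for each type $\tau=0,\dots,g-1$, followed by one *delay layer*. Replace each vertex $v$ by a set $T_v$ of unit-length tasks.

- If $v$ is in a work layer of type $\tau$, then $T_v$ is a single task of type $\tau$.
- If $v$ is in a delay layer, then $T_v$ is a chain of $n$ null tasks.
- For each arc $(u,v)$, every task of $T_u$ precedes every task of $T_v$.

The instance has polynomial size.

#### Completeness

**Lemma 7.** *In the YES Case there is a non-preemptive schedule of makespan at most $(1+2/R)^2Rn$.*

*Proof.* Divide time into *periods* of length $P=\lceil(1+\delta)n/Q\rceil$, numbered from $0$. Since $n\ge QR$, we have
$$n\le QP\le(1+2/R)n.$$
Schedule part $b$ of each layer in round $\rho$ as follows.

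- For the work layer of type $\tau$, run the tasks one at a time in period $\rho(Q+g)+\tau+b$. There are at most $P$ of them.
- For the delay layer, start all the chains at the beginning of period $\rho(Q+g)+g+b$ and run them in parallel.

The chains in the second step finish within $Q$ periods. They are therefore complete when period $(\rho+1)(Q+g)+b$ begins, which is when part $b$ of the next layer starts. Thus part $b$ of every layer finishes by the time that part $b$ of the next layer starts. Parts with larger indices start later still, so all precedence constraints hold.

The map $(\rho,b)\mapsto\rho(Q+g)+b$ is injective, so at most one task of each type runs at any moment. By Observation 6, the running tasks fit. The schedule uses at most $R(Q+g)+Q=(R+2)Q$ periods, which gives the bound. ∎

#### Soundness

**Lemma 8.** *In the NO Case every schedule, even a preemptive one, has makespan at least $(1-2/R)(1+sh_I)Rn$.*

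*Proof.* Say that a vertex $v$ starts when the first task of $T_v$ starts, and finishes when the last task of $T_v$ finishes. Let $n'=\lceil\delta n\rceil$. In layer $\ell$, let $\alpha_\ell$ be the $n'$-th smallest start time and $\beta_\ell$ the $n'$-th largest finishing time.

Some arc goes from the $n'$ vertices of $V_\ell$ that finish last to the $n'$ vertices of $V_{\ell+1}$ that start first. Hence $\beta_\ell\le\alpha_{\ell+1}$.

At most $n'-1$ vertices of $V_\ell$ start before $\alpha_\ell$, and at most $n'-1$ finish after $\beta_\ell$. So at least $(1-2\delta)n>0$ of its vertices are processed entirely within $[\alpha_\ell,\beta_\ell]$. For a work layer of type $(r,i)$, Observation 6 gives
$$\beta_\ell-\alpha_\ell\ge(1-2\delta)\,n/a_i.$$
For a delay layer, the interval contains a whole chain, so $\beta_\ell-\alpha_\ell\ge n$.

The $k$ intervals have disjoint interiors. Summing their lengths proves the lemma. ∎

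The ratio of the bounds in Lemmas 8 and 7 tends to $1+hs$ as $I$ and $R$ grow. This proves the lower bound for unit-time tasks and for preemptive tasks. Since $n_0$ is arbitrary, an additive constant does not help.

### 4.2 Limited processors

Add one more work layer to each round, so that now $g=sI+1$. For a vertex $v$ of this layer, let $T_v$ consist of $M=R(g+Rn)$ mutually incomparable null tasks. Set
$$m=M+g+Rn=(1+1/R)M.$$

In the YES Case, use the schedule of Lemma 7 and run the $M$ tasks of each new vertex simultaneously. At any moment it runs at most $g-1$ tasks with positive demand, $M$ new tasks and $Rn$ chain tasks. So $m$ processors suffice.

In the NO Case, each new layer $\ell$ satisfies
$$\beta_\ell-\alpha_\ell\ge(1-2\delta)\frac{nM}{m}=\frac{1-2/R}{1+1/R}\,n,$$
and the bounds for the other layers are unchanged. The gap therefore tends to $2+hs$. This completes the lower bounds in Theorem 2.

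### 4.3 Assembly line balancing

Use a single round and omit the delay layer. Thus $k=g=sI$, with $Q$, $\delta$ and $n_0$ as in Section 4.1.

In the YES Case, treat each time step of the schedule in Lemma 7 as a bin. This uses at most $(Q+g)P\le(1+2/R)^2n$ bins.

In the NO Case, let $\alpha_\ell$ and $\beta_\ell$ be the $n'$-th smallest and $n'$-th largest bin index of a task in layer $\ell$. As before, $\beta_\ell\le\alpha_{\ell+1}$. A layer of type $(r,i)$ satisfies
$$\beta_\ell-\alpha_\ell+1\ge(1-2\delta)n/a_i.$$
Hence at least $(1-2/R)sh_In-g$ bins are needed. Taking $I$, $R$ and then $n_0$ large proves the lower bound in Theorem 3.

## 5 Upper Bounds

### 5.1 Weights

A size $x\in(\frac1{q+1},\frac1q]$ has *class* $q$. Following [10], give it the *bonus* $e(x)=\frac1{q(q+1)}$ and the *weight* $\operatorname{wt}(x)=x+e(x)$. Set $e(0)=\operatorname{wt}(0)=0$. For a size of class $q$,
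$$\frac{x}{q+1}\le e(x)<\frac xq,\qquad \operatorname{wt}(x)>\frac1q. \tag{1}$$

**Lemma 9.** *Every set of tasks that fits satisfies $\sum_j\operatorname{wt}(x_j)\le hs$.*

*Proof.* We claim that positive sizes of total at most $1/a_i$ have total bonus at most $\sum_{i'>i}1/a_{i'}$. We use induction on the number of sizes.

If some size exceeds $1/(a_i+1)$, its bonus is $1/a_{i+1}$. The remaining sizes sum to less than $1/a_{i+1}$, and the induction hypothesis applies to them. Otherwise every class is at least $a_i+1$. By (1), the total bonus is then at most $1/(a_i(a_i+1))=1/a_{i+1}$. This proves the claim.

Taking $i=1$ shows that sizes of total at most $1$ have total weight at most $h$. Now assign each task to a resource at which its size is attained. The sizes assigned to any one resource sum to at most $1$. ∎

*First Fit Decreasing* (FFD) considers the tasks in order of non-increasing size. It puts each task in the first bin that holds fewer than $m$ tasks and whose total size would remain at most $1$. Every resulting bin fits. For $m=\infty$, the next lemma is due to Epstein and Levin [10].

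**Lemma 10.** *FFD uses at most $1+\sum_j\bigl(\operatorname{wt}(x_j)+1/m\bigr)$ bins.*

*Proof.* Give task $j$ the value $\operatorname{wt}(x_j)+1/m$. Suppose FFD uses $Y\ge2$ bins, and stop it just after it opens the last bin, with a task of size $z$. We show that the tasks packed so far have total value at least $Y-1$.

Call one of the first $Y-1$ bins *deficient* if its value is less than $1$. A deficient bin has fewer than $m$ tasks. If $z=0$ there is no deficient bin, so assume $z>0$ and let $q$ be its class. A deficient bin has total size greater than $1-1/q$, and all its tasks have class at most $q$.

Let $c$ be the class of the first task in a deficient bin. Suppose a later bin is also opened by a task of class $c$. At that moment, the deficient bin contains only tasks of class $c$. It contains at least $c$ of them, since any $c$ tasks of this class have total size at most $1$. By (1), its value exceeds $1$, a contradiction. So the deficient bins have distinct values of $c$, all smaller than $q$.

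Every task in a deficient bin has bonus at least $1/(q+1)$ times its size. The bonus of the first task exceeds this estimate by at least $\frac1{c(c+1)}-\frac1{c(q+1)}$. The value of the bin is therefore at least
$$\Bigl(1-\frac1q\Bigr)\frac{q+2}{q+1}+\frac{q-c}{c(c+1)(q+1)}
=1-\frac2{q(q+1)}+\frac{q-c}{c(c+1)(q+1)}.$$
If $q\ge2c+1$, then $q(q-c)\ge2c(c+1)$ and this expression is at least $1$. Hence $q/2\le c<q$, and there are at most $q/2$ deficient bins.

Each deficient bin falls short of $1$ by at most $2/(q(q+1))$. The total shortfall is at most $1/(q+1)<z$, which the task in the last bin covers. ∎

### 5.2 Unit-time and preemptive tasks

The algorithm has three steps.

1. Ignore the resources and processors, and start each task as early as possible. The makespan $L$ of this schedule is the length of a longest chain, so $L\le\mathrm{OPT}$.
2. Cut $[0,L]$ into *slices* at all start and finishing times. The tasks running in a slice are mutually incomparable.
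3. Process the slices in order. For a slice of length $\lambda$, pack its tasks by FFD and run the bins one after another, each for time $\lambda$.

This takes polynomial time and produces a feasible schedule. For unit-time tasks every slice has length $1$, so no task is preempted.

By Lemma 10, the makespan is at most
$$L+\sum_jp_j\bigl(\operatorname{wt}(x_j)+1/m\bigr).$$
Integrating Lemma 9 over an optimal schedule gives $\sum_jp_j\operatorname{wt}(x_j)\le hs\cdot\mathrm{OPT}$. If $m$ is finite, then also $\sum_jp_j/m\le\mathrm{OPT}$. The ratio is thus $1+hs$ without a processor limit and $2+hs$ with one. This completes the proofs of Theorems 1 and 2.

### 5.3 Assembly line balancing

Let $K=\lceil\sqrt s\rceil+1$. The *closure* of an unpacked task consists of the task and all its unpacked predecessors. The algorithm works in rounds. Each round packs the set $U$ of tasks whose closure fits at the start of that round.

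After $t$ rounds, all tasks in the first $t$ bins of an optimal solution have been packed. Indeed, by induction, at the start of round $t$ the closure of any unpacked task of bin $t$ lies within that bin. So there are at most OPT rounds.

A round has three steps.

1. While some unpacked task of $U$ has a closure of total size at least $1$, put that closure in a new bin. This bin fits and has weight at least $1$.
2. For each remaining $j\in U$, let $y_j<1$ be the total size of its closure. Assign $j$ to *stage* $\lfloor Ky_j\rfloor$.
3. Process the $K$ stages in increasing order. In each stage, first pack the tasks of size at least $1/K$ by FFD. Then pack the others by Next Fit, using their sizes and a topological order.

If $j'$ precedes $j$ in Step 2, then $y_j\ge y_{j'}+x_j$. Thus the order of the stages respects precedence, and a task of size at least $1/K$ has no predecessor in its own stage. The packing is feasible.

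In each stage, every Next Fit bin except the last has total size greater than $1-1/K$. Together with Lemma 10, this shows that a stage uses at most two bins more than $K/(K-1)$ times its weight. By Lemma 9, the total number of bins is at most
$$\Bigl(\frac K{K-1}\,hs+2K\Bigr)\mathrm{OPT}\le\bigl(hs+h\sqrt s+2\sqrt s+4\bigr)\mathrm{OPT}\le\bigl(hs+8\sqrt s\bigr)\mathrm{OPT}.$$
This completes the proof of Theorem 3.

## 6 Discussion

Theorems 1 and 2 determine the threshold for every fixed number of resources. In the worst case, a polynomial-time algorithm can do no better than to process the levels of the order one at a time and pack each level greedily.

Two related questions are not settled here. Theorem 3 identifies only the leading term for assembly line balancing, and for one resource it leaves a gap between $h$ and the classical ratio $2$. Also, the lower bound $2+hs$ needs a number of processors that grows with the input, so it does not determine the threshold when both $m$ and $s$ are fixed.

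## References

[1] J. Augustine, S. Banerjee and S. Irani. Strip packing with precedence constraints and strip packing with release times. *Theoret. Comput. Sci.* 410, 2009.

[2] B. S. Baker and E. G. Coffman, Jr. A tight asymptotic bound for next-fit-decreasing bin-packing. *SIAM J. Algebraic Discrete Methods* 2, 1981.

[3] N. Bansal and S. Khot. Optimal long code test with one free bit. FOCS 2009.

[4] A. Bazzi and A. Norouzi-Fard. Towards tight lower bounds for scheduling problems. ESA 2015; arXiv:1507.01906.

[5] S. Boucheron, G. Lugosi and P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.

[6] N. Bansal, M. Eliáš and A. Khan. Improved approximation for vector bin packing. SODA 2016.

[7] É. Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558.

[8] R. Das and H. Sun. Almost tight approximation hardness and online algorithms for resource scheduling. arXiv:2509.01086.

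[9] M. Dell'Amico, J. C. Díaz Díaz and M. Iori. The bin packing problem with precedence constraints. *Oper. Res.* 60, 2012.

[10] L. Epstein and A. Levin. On bin packing with conflicts. *SIAM J. Optim.* 19, 2008.

[11] V. Fagnon, I. Kacem, G. Lucarelli and B. Simon. Scheduling on hybrid platforms: improved approximability window. LATIN 2020.

[12] M. R. Garey and R. L. Graham. Bounds for multiprocessor scheduling with resource constraints. *SIAM J. Comput.* 4, 1975.

[13] M. R. Garey, R. L. Graham, D. S. Johnson and A. C. Yao. Resource constrained scheduling as generalized bin packing. *J. Combin. Theory Ser. A* 21:257–298, 1976.

[14] V. Guruswami, X. Ren and S. Tang. Inapproximability of unique-machine precedence scheduling for unit-length jobs. arXiv:2607.26590.

[15] K. Jansen and F. Ohnesorge. The approximation threshold for moldable precedence scheduling. arXiv:2612.48269.

[16] C. C. Lee and D. T. Lee. A simple on-line bin-packing algorithm. *J. ACM* 32, 1985.

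[17] OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, September 2026.

[18] M. Queyranne. Bounds for assembly line balancing heuristics. *Oper. Res.* 33, 1985.

[19] S. Sandeep. Almost optimal inapproximability of multidimensional packing problems. FOCS 2021.

[20] O. Svensson. Hardness of precedence constrained scheduling on identical machines. *SIAM J. Comput.* 40, 2011.

[21] D. S. Johnson, A. Demers, J. D. Ullman, M. R. Garey and R. L. Graham. Worst-case performance bounds for simple one-dimensional packing algorithms. *SIAM J. Comput.* 3, 1974.

## A Proof of Theorem 5

As in [15], the vertices of a layer are words, and in the YES Case we order them by counting letters on one side of the sparse cut.

Call a pair $(\omega,\omega')$ of random elements of a finite set *$\kappa$-mixing* if its law is symmetric and its marginal $\mu$ satisfies
$$\Pr[\omega\notin B,\ \omega'\in B]\ge\kappa\,\mu(B)(1-\mu(B))\qquad\text{for every set }B.$$

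**Lemma 11.** *Let $(\omega_c,\omega'_c)$, for $1\le c\le D$, be independent copies of a $\kappa$-mixing pair on $\Omega$ with marginal $\mu$. Let $S\subseteq\Omega^D$ satisfy $\mu^D(S)\ge\delta>0$, and set*
$$\Phi=\min_{x\in S}\bigl|\{c:x_c\notin\{\omega_c,\omega'_c\}\}\bigr|.$$
*Then $\mathbb E\Phi\le2/(\kappa\delta)$.*

*Proof.* Activate each coordinate independently with probability $p$. Let $L_c=\{\omega_c,\omega'_c\}$ if $c$ is active, and $L_c=\{\omega_c\}$ otherwise. Define
$$\Phi_p=\min_{x\in S}|\{c:x_c\notin L_c\}|,\qquad \varphi(p)=\mathbb E\Phi_p.$$

Condition on all coordinates except $c$. Let $B_c$ be the set of values $x_c$ taken by those $x\in S$ that minimise the number of mismatches outside $c$. Put $\beta_c=\mu(B_c)$. Then $\Phi_p$ equals a constant plus the indicator of the event $L_c\cap B_c=\emptyset$.

This event has probability at most $1-\beta_c$, and its complement has probability at most $2\beta_c$. So the conditional variance of $\Phi_p$ is at most $2\beta_c(1-\beta_c)$. Moreover, activating $c$ lowers the conditional expectation by at least $\kappa\beta_c(1-\beta_c)$.

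The Efron–Stein inequality [5] bounds the variance of a function of independent variables by the sum of these expected conditional variances. Hence
$$-\varphi'(p)\ge\kappa\sum_c\mathbb E[\beta_c(1-\beta_c)]\ge\frac\kappa2\operatorname{Var}\Phi_p\ge\frac{\kappa\delta}2\varphi(p)^2.$$
The last step holds because $\Phi_p=0$ with probability at least $\delta$.

If $\varphi(1)=0$ we are done. Otherwise $\varphi>0$ on $[0,1]$ and $(1/\varphi)'\ge\kappa\delta/2$, so $1/\varphi(1)\ge\kappa\delta/2$. ∎

**Lemma 12.** *Let $(v,v')$ be $\kappa$-mixing with $\kappa\le1$, and associate a distribution $\mathcal D_v$ on $\Omega$ with each value $v$. Given $(v,v')$, draw $\omega\sim\mathcal D_v$ and $\omega'\sim\mathcal D_{v'}$ independently. Then $(\omega,\omega')$ is $\kappa/4$-mixing.*

*Proof.* Symmetry is clear. Fix $B\subseteq\Omega$, and put $\psi(v)=\mathcal D_v(B)$ and $\beta=\mathbb E\psi(v)$. Let
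$$\sigma=2\Pr[\omega\notin B,\omega'\in B]=\mathbb E\bigl[\psi(v)(1-\psi(v'))+\psi(v')(1-\psi(v))\bigr].$$
Let $B_0=\{v:\psi(v)\ge1/2\}$ and $\beta_0=\Pr[v\in B_0]$.

The expression inside the expectation is at least $\min\{\psi(v),1-\psi(v)\}$, so $\sigma\ge|\beta-\beta_0|$. It is also at least $1/2$ whenever $B_0$ separates $v$ from $v'$, so $\sigma\ge\kappa\beta_0(1-\beta_0)$. Therefore
$$\beta(1-\beta)\le\beta_0(1-\beta_0)+|\beta-\beta_0|\le2\sigma/\kappa.\qquad∎$$

#### Reduction

We may assume that $\delta$ is rational. Let $\delta'=\delta/2$. There is an absolute constant $C$ such that every point probability of $\mathrm{Bin}(D,\alpha)$ is at most $C/\sqrt D$ when $\eta/2\le\alpha\le1-\eta/2$. Choose the following constants, in order:

- a rational $\gamma>0$ with $(C+3)\gamma\le\delta'/Q$, and $\lambda=\gamma^2/2^{k+2}$;
- an integer $H\ge34k/(\lambda\gamma^2\delta'^2)$, and the corresponding $W$ from Theorem 4;
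- a perfect square $D$ with $\sqrt D\ge\max\{C/\gamma,\ (2W+1)H\lambda\}$;
- $t=\lambda/\sqrt D$ and $\Delta=17/(tH\delta'^2)$.

Note that $H\ge2$ and $(2W+1)tH\le1$.

Let $J$ be the graph from Theorem 4, and let $W_0\le W$ be its total weight. Let $u$ be the uniform distribution on $V(J)$. Let $\xi$ be the distribution proportional to weighted degree, with $\xi=u$ if $W_0=0$. Define a symmetric distribution on pairs of vertices by
$$\pi(v,v')=t\,w(vv')+t\bigl(\xi(v)u(v')+u(v)\xi(v')\bigr)+\mathbf 1_{v=v'}\bigl(1-2t(W_0+1)\bigr)u(v).$$
Its marginal is $\mu=\theta\xi+(1-\theta)u$, where $\theta=(2W_0+1)t\le1/H\le1/2$.

The *letters* of layer $\ell$ are the tuples in $\Omega_\ell=V(J)^{2^{\ell-1}}$. We define distributions $\mathcal D_{\ell,v}$ on letters whose first entry is $v$. The distribution $\mathcal D_{1,v}$ is concentrated on $v$. To sample from $\mathcal D_{\ell+1,v}$, first draw $v'$ from $\pi(v,\cdot)/\mu(v)$. Then concatenate independent samples from $\mathcal D_{\ell,v}$ and $\mathcal D_{\ell,v'}$.

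Let $\mathcal D_\ell=\sum_v\mu(v)\mathcal D_{\ell,v}$. Each half of a letter drawn from $\mathcal D_{\ell+1}$ has law $\mathcal D_\ell$.

Layer $\ell$ consists of the *words* in $\Omega_\ell^D$, weighted by $\mathcal D_\ell^D$. Draw an arc from $x\in\Omega_\ell^D$ to $y\in\Omega_{\ell+1}^D$ if $x_c$ equals one of the two halves of $y_c$ for all but at most $\Delta$ coordinates $c$. This weighted graph can be constructed in polynomial time.

#### Completeness

Let $A$ be the set from Theorem 4. Then $\eta/2\le\mu(A)\le1-\eta/2$, and a pair drawn from $\pi$ is separated by $A$ with probability at most $4t$.

Call a letter *mixed* if it has entries on both sides of the cut. The probability $\chi_\ell$ of a mixed letter in layer $\ell$ satisfies $\chi_1=0$ and $\chi_{\ell+1}\le2\chi_\ell+4t$. Hence $\chi_\ell\le2^{k+1}t$.

For a word $y$ in layer $\ell$, let
$$f(y)=|\{c:y_c\text{ has an entry in }A\}|+(\ell-1)\Delta.$$
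The function $f$ does not decrease along an arc.

Let $X(y)$ count the letters of $y$ whose first entry is in $A$. In every layer, $X$ has law $\mathrm{Bin}(D,\mu(A))$. Also $f\ge X$, and
$$\mathbb E[f-X]\le2^{k+1}tD+k\Delta\le\gamma^2\sqrt D.$$
Thus $f-X\le\gamma\sqrt D$, except with probability at most $\gamma$.

Let $F(z)=\Pr[X<z]$, and assign $y$ to the part with index $\min\{Q-1,\lfloor QF(f(y))\rfloor\}$. This index does not decrease along an arc.

Every point probability of $X$ is at most $C/\sqrt D\le\gamma$. If $f-X\le\gamma\sqrt D$, it follows that
$$0\le F(f)-F(X)\le(C+1)\gamma.$$
For such words, membership in a given part confines $F(X)$ to an interval of length $1/Q+(C+1)\gamma$. The probability that $F(X)$ lies in an interval is at most its length plus $\gamma$. So each part has weight at most
$$1/Q+(C+3)\gamma\le(1+\delta')/Q.$$

#### Soundness

Suppose the formula is unsatisfiable. For $B\subseteq V(J)$ with $u(B)\le1/2$,
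$$\pi(\bar B\times B)\ge t\,w(\partial B)+t\,u(\bar B)\xi(B)\ge\frac{tH}2u(B)+\frac t2\xi(B)\ge\frac{tH}2\mu(B),$$
where the last step uses $\theta H\le1$. Since $\pi$ is symmetric, the remaining sets are covered by taking complements. So $\pi$ is $tH/2$-mixing. By Lemma 12, the two halves of a letter drawn from $\mathcal D_{\ell+1}$ form a $tH/8$-mixing pair.

Let $S$ be a set of words of weight at least $\delta'$ in layer $\ell$. A word of layer $\ell+1$ receives no arc from $S$ exactly when $\Phi>\Delta$, in the notation of Lemma 11. By that lemma and Markov's inequality, such words have total weight at most
$$\frac{16}{tH\delta'\Delta}=\frac{16}{17}\delta'<\delta'.$$
Hence $S$ has an arc to every set of weight at least $\delta'$ in the next layer.

#### Removing the weights

Let $N$ be the largest number of words in a layer, and let $n=\max\{n_0,\lceil2QN/\delta\rceil\}$. Replace each word of weight $p$ by $\lfloor np\rfloor$ or $\lceil np\rceil$ copies, so that each layer has exactly $n$ vertices. Copies inherit all arcs.

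The number of copies of any set of words differs from $n$ times its weight by at most $N\le\delta'n/Q$. In the YES Case, each part therefore has at most $(1+\delta)n/Q$ vertices. In the NO Case, any $\delta n$ vertices of a layer come from words of total weight at least $\delta'$. This proves Theorem 5. ∎

## B The Decreasing-Demand Rule

At each time step, this rule scans the tasks whose predecessors have finished, in order of non-increasing size. It starts every task that still fits. The following example matches the upper bound in [13]. Its sizes are perturbations of $1/2$, $1/3$ and $1/6$, as in the classical example for First Fit [21].

**Proposition 13.** *The asymptotic worst-case ratio of the decreasing-demand rule is at least $17s/10+1$.*

*Proof.* Fix an integer $N$. Let $T=10N^2$, and let $\gamma_j=10^{j-N-3}$ for $1\le j\le N$. For each resource and each $j$, create three *phases*. A phase consists of identical *bundles* of tasks and one *gate* task, all using only that resource.

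| Number of bundles | Sizes in each bundle | Size of the gate |
|---|---|---|
| $10N$ | $\frac12+\gamma_1$ | $\frac12$ |
| $5N$ | $\frac13-2\gamma_j$ and $\frac13+6\gamma_j$ | $\frac13-3\gamma_j$ |
| $2N$ | four of $\frac16-2\gamma_j$, and one of $\frac16+12\gamma_j$ | $\frac16-3\gamma_j$ |

In each phase, a bundle fits, but a bundle together with the gate does not. The gate is smaller than every task of a bundle.

Give each phase a chain $c_1,c_2,\dots$ of null tasks, one for each bundle. Task $c_i$ precedes the $i$-th bundle, and $c_1$ also precedes the gate. Order the phases arbitrarily, and let each gate precede the task $c_1$ of the next phase. The last gate precedes a final chain of $T$ null tasks.

Within a phase, the rule runs one bundle per step and rejects the gate until all bundles are finished. Its makespan is therefore at least
$$17sN^2+T=(17s/10+1)T.$$

A better schedule first runs all the tasks $c_1$ and all the gates, in $6sN$ steps. It then finishes the chains of all phases in parallel, in at most $10N$ steps. The bundle tasks now have no unfinished predecessors. For each resource and each $j<N$, form $10N$ pairs:

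- Pair the $5N$ tasks of size $\frac13+6\gamma_j$ with tasks of size $\frac16-2\gamma_{j+1}$.
- Pair the $2N$ tasks of size $\frac16+12\gamma_j$ with tasks of size $\frac13-2\gamma_{j+1}$.
- Pair the remaining $3N$ tasks of size $\frac13-2\gamma_{j+1}$ with the remaining $3N$ tasks of size $\frac16-2\gamma_{j+1}$.

Each pair has total size at most $\frac12-\gamma_1$, so it can run alongside a task of size $\frac12+\gamma_1$. Only $30N$ tasks per resource are left over, and we run these one at a time. The different resources and the final chain proceed in parallel.

Thus $\mathrm{OPT}\le T+O(sN)$. Letting $N$ grow proves the proposition. ∎
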